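\documentclass[10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\dd}{\partial}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\bk}{\mathbf{k}}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
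\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Lagrangian disk surgeries realize the cluster exchange graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Legendrian link of any braid variety of type $A$, we construct a family of embedded exact Lagrangian fillings with compressing disks that is closed under disk surgery, contains all Demazure weave fillings, and has exactly one Hamiltonian isotopy class in each cluster seed. Thus two sequences of surgeries give Hamiltonian isotopic fillings if and only if they give the same seed. The main new technique is to carry along the surgeries a Legendrian graph whose complement is a standard contact handlebody.
\end{abstract}

\maketitle

\section{Introduction}

Casals and Gao \cite{CG} proved that every cluster seed of the rainbow closure of a positive braid is reached by some sequence of Lagrangian disk surgeries. Many sequences lead to the same seed, and their construction produces one filling for each sequence. We show that the disks can be chosen so that the filling depends only on the seed. The result holds for all braid varieties of type $A$.

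\medskip
{\bf Scientific context}. Let $\eta$ be a positive braid word on $n$ strands. Its closure is the front of a Legendrian link in $J^1S^1$. We embed $J^1S^1$ in $(S^3,\xi_{st})$ as a neighborhood of the standard unknot and call the resulting link $\La(\eta)$. Let $\Delta$ be the half twist and $\beta$ a word with Demazure product $w_0$. The moduli space of sheaves, or augmentations, of $\La(\beta\Delta)$ with one marked point per strand is the braid variety $X(\beta)$. The rainbow closure of $\alpha$ is the case $\beta=\alpha\Delta$. The different choice of marked points in \cite{CG} only changes the variety by a torus factor.

The ring $\C[X(\beta)]$ is a cluster algebra \cite{CGGLSS}. A seed $\fs$, always taken up to relabeling, determines and is determined by a torus $T_\fs\subset X(\beta)$ \cite[Prop.~5.3]{CKQ}. An embedded exact Lagrangian filling $L\subset\R^4$ also gives a torus $T_L\subset X(\beta)$, which is a Hamiltonian isotopy invariant. A Demazure weave $\fw$ is a reduction of $\beta$ to $\Delta$ by braid moves and moves $\s_i^2\to\s_i$. It gives a filling $L_\fw$ and a seed $\fs_\fw$ with the same torus \cite{CZ,CGGLSS}.

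\medskip
{\bf The Question}. It is conjectured that fillings and seeds are in bijection, see \cite[Section 5]{Cas22} and \cite{CG}. The following is known.
\begin{itemize}
\item[-] Every seed contains a filling. This is the main result of \cite{CG} for rainbow closures, and it is stated for braid varieties in the survey \cite[Theorem D]{Cas26}.
\item[-] All fillings have been classified for the unknot \cite{EP} and the Hopf link \cite{Tho}. In general, we know of no earlier result that identifies the fillings given by two sequences of surgeries, or by two Demazure weaves, with the same seed.
\end{itemize}
One could try to compare two sequences through local relations, such as squares and pentagons. We do not know whether these generate all loops in the exchange graph of $\C[X(\beta)]$, and the argument below does not use any such presentation.

\medskip
{\bf The Main Result}. An $\bL$-compressing system $\Gamma$ for $L$ is a collection of embedded curves in $L$, whose classes are part of a basis of $H_1(L;\Z)$, together with disjoint embedded Lagrangian disks in $\R^4\setminus L$ attached along their conormals. It is called a partial system in \cite{CG}. Hamiltonian isotopies are compactly supported.

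\begin{thm}\label{thm:main}
Let $\beta$ be a positive braid word with Demazure product $w_0$. To every cluster seed $\fs$ of $\C[X(\beta)]$ one can assign an embedded exact Lagrangian filling $L_\fs$ of $\La(\beta\Delta)$ and an $\bL$-compressing system $\Gamma_\fs$, with one curve for each mutable vertex, such that:
\begin{itemize}
\item[(i)] $T_{L_\fs}=T_\fs$, and the curves of $\Gamma_\fs$ are dual to the mutable cluster variables of $\fs$.
\item[(ii)] For every mutable vertex $k$, surgery on $L_\fs$ along the $k$th disk turns $\Gamma_\fs$ into an $\bL$-compressing system. After triple point and bigon moves, the resulting pair is Hamiltonian isotopic to $(L_{\mu_k\fs},\Gamma_{\mu_k\fs})$.
\item[(iii)] For every Demazure weave $\fw$, the filling $L_{\fs_\fw}$ is Hamiltonian isotopic to $L_\fw$.
\end{itemize}
\end{thm}

Part (i) recovers the existence statement above, by a proof that does not rely on it. The new content is in (ii) and (iii), where the fillings are indexed by seeds and not by mutation sequences. Since distinct seeds have distinct tori, we obtain:

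\begin{cor}\label{cor:main}
The fillings obtained from any $(L_\fs,\Gamma_\fs)$ by iterated disk surgeries are, up to Hamiltonian isotopy, in bijection with the seeds of $\C[X(\beta)]$, and the graph of these surgeries is the exchange graph. Two Demazure weave fillings are Hamiltonian isotopic if and only if they have the same seed.
\end{cor}

This proves the injectivity conjecture of \cite{CG} on the fillings produced by surgeries from our systems. It does not prove the full conjecture: we do not show that every filling with a cluster torus is one of the $L_\fs$.

The proof adds Lagrangian half-disks to the skeleton, with boundary at infinity the short Legendrian arcs at the crossings of the braid. Surgeries leave the resulting Legendrian graph fixed. If a sequence of surgeries returns to the same seed, we show that the skeleton returns to an isomorphic one. The two fillings then differ by a contactomorphism of the complement of the graph. This complement is a standard handlebody, whose contactomorphism group is connected \cite{FMP}.

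Mutation of curves and skeleta is due to Shende, Treumann and Williams \cite{STW}. The use of rigidity and bigon removal to iterate it is due to \cite{CG}. Our notion of rigidity is a Koszul dual form of the one in \cite{DWZ}, and the exclusion of 2-cycles by traces follows \cite{DWZ,GLS}. Simple-minded collections for Demazure weaves, in a different category, appear in \cite{CC}.

\medskip
{\bf Structure of the manuscript}. Section \ref{sec:rigid} defines rigid configurations and proves that their mutations depend only on the seed. Section \ref{sec:words} constructs a rigid configuration for each braid word. Section \ref{sec:pres} relates it to the Legendrian graph of the braid. Section \ref{sec:proof} proves Theorem \ref{thm:main}.

\section{Rigid configurations}\label{sec:rigid}

Throughout, $\Sigma$ is a compact oriented surface without closed components.

\subsection{Configurations and their mutations}

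\begin{definition}
A \emph{configuration} $K$ on $\Sigma$ is a finite labeled collection of oriented embedded circles, called \emph{curves}, and oriented properly embedded \emph{arcs}. These \emph{members} are in general position, and the classes of the curves are part of a basis of $H_1(\Sigma;\Z)$. We call $K$ \emph{minimal} if any two lifts of members to the universal cover meet at most once. We call it \emph{taut} if the common points of any two lifts occur in opposite orders along them.\hfill$\Box$
\end{definition}

Isotopies of arcs fix their ends. Two configurations are \emph{isomorphic} if an orientation-preserving diffeomorphism matches the isotopy classes of their members. It must preserve the labels of the arcs, but it may permute those of the curves.

The \emph{planar moves} are ambient isotopies, triple point moves, and bigon moves. A bigon move removes an empty bigon whose boundary is an oriented cycle. Planar moves lift to Legendrian isotopies of the conormal lifts.

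For a curve $\g$, let $\tau_\g$ be the Dehn twist acting on homology by $\delta\mapsto\delta+\langle\delta,\g\rangle\g$. The \emph{mutation} $\mu_\g^\pm$ acts on isotopy classes. It reverses $\g$, replaces each member $\delta$ with $\pm\langle\delta,\g\rangle>0$ by $\tau_\g^{\pm1}\delta$, and keeps the others. The inverse of $\mu^+_\g$ is $\mu^-_{-\g}$. The intersection matrix of the curves changes by matrix mutation.

Call $\g$ \emph{coherent} in a minimal configuration if it meets each other member with constant sign. Then $\mu_\g^-K=\tau_\g^{-1}\mu_\g^+K$, and we write $\mu_\g K$ for this isomorphism class. It is represented by the \emph{$\g$-exchange} of \cite{STW,CG}, which twists the positive strands inside a thin annulus around $\g$.

\begin{lemma}\label{lem:planar}
\begin{itemize}
\item[(a)] A taut configuration can be made minimal by planar moves.
\item[(b)] Two minimal configurations with isotopic members are related by triple point moves and ambient isotopies.
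\item[(c)] If $K$ is minimal and $\g$ is coherent, then the $\g$-exchange of $K$ is taut.
\end{itemize}
\end{lemma}

\begin{proof}
(a) A non-minimal configuration has an embedded bigon. An innermost one can be emptied by triple point moves, by the argument of Steinitz, see \cite{HS} or \cite[Section 2]{CG}. Its boundary is an oriented cycle by tautness, so a bigon move removes it. These moves preserve tautness, and we iterate.

(b) For closed curves this is a theorem of Hass--Scott and Paterson \cite{HS,Pat}. To treat arcs, close each of them through its own band. The cocore of such a band meets the configuration once, so it avoids all empty triangles.

(c) Unless one member is positive and the other negative with respect to $\g$, a pair of members changes by a diffeomorphism and stays minimal. So let $\delta$ be positive and $\delta'$ negative. The preimage of the annulus cuts the universal cover into strips and complementary regions, arranged in a tree. After the exchange, lifts of $\delta$ and $\delta'$ follow geodesics in this tree and cross their common strips in opposite directions. They meet at most once in each strip. They meet at most once in each region, where they are pieces of lifts of the original members. Hence their common points occur in opposite orders.
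\end{proof}

\begin{definition}\label{def:double}
Let $a$ be an arc of $K$. Attach a band $x$ to $\Sigma$, directed from the initial end of $a$ to the terminal end. Paths are composed from left to right, and $\widehat a=ax^{-1}$ is the \emph{closure} of $a$. The \emph{double} of $K$ along $a$ is obtained by replacing $a$ with the curve $\widehat a$ and two arcs $a',a''$. Both run once along $x$. The ends of $a'$ lie just before the feet of $x$, for the boundary orientation, and those of $a''$ lie just after them.\hfill$\Box$
\end{definition}

After sliding their ends onto the sides of $x$, the arcs $a',a''$ become cocores of $x$ that cross once.

\subsection{Rigidity}

Let $C=\{\g_1,\ldots,\g_r\}$ be a configuration without arcs. By the homological assumption, $\Sigma$ has a Liouville form and a framing for which all $\g_i$ are exact and graded. We regard them as objects of the Fukaya category over $\F_2$, with grading reduced modulo $2$. We use the following standard facts, see \cite{Sei}.
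\begin{itemize}
\item[-] $HF(\g,\g)$ is spanned by the unit $e$ and an odd class $t$.
\item[-] For non-isotopic curves, $HF(\g,\g')$ has as a basis their intersection points in minimal position, with parity given by the sign.
\item[-] The coefficient of $t$ in the product is a symmetric nondegenerate pairing.
\item[-] Dehn twists act on objects by twist functors \cite[Cor.~17.17]{Sei}.
\end{itemize}
Isomorphic curves are isotopic. Otherwise they would meet twice, and $HF(\tau_\g\g',\g')$ would have rank both $4$ and $2$.

A \emph{model} for $C$ is a minimal, strictly unital, $\Z/2$-graded $A_\infty$-category $\cA$ quasi-isomorphic to the full subcategory on $C$. Call its objects $S_1,\ldots,S_r$. Give $e$ weight $0$ and $t$ weight $3$. Give odd and even morphisms between distinct objects weights $1$ and $2$, respectively. If a term of weight $w$ occurs in a product $m_d(x_d,\ldots,x_1)$, then
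\[
2+\sum_i(|x_i|-1)-w=2p\quad\text{for an integer }p\geq0.
\]
Indeed, the left side is even. It is zero if some $x_i$ is a unit, and it is at least $-1$ otherwise. Multiplying each such term by $u^p$ defines a $\Z$-graded $A_\infty$-category $\cA_u$ over $\F_2[u]$, with $|u|=2$. Its specialization at $u=1$ is $\cA$. Let $\cA_0$ be its specialization at $u=0$.

\begin{definition}
The collection $C$ is \emph{rigid} if it has a model with $\dim\HH_0(\cA_0)=r$. A configuration $K$ with set of curves $C$ is \emph{rigid} if $C$ is rigid and $C\cup\{\widehat a\}$ is rigid for each arc $a$.\hfill$\Box$
\end{definition}

Rigidity is unaffected by adding or deleting bands that the curves avoid.

Consider any minimal, strictly unital, $\Z$-graded category spanned by its units and by morphisms of positive degree. A normalized Hochschild chain $x_0[x_1|\cdots|x_d]$ has degree $|x_0|+\sum(|x_i|-1)\geq0$, and the differential raises degree. So $\HH_0$ is the space of cycles of degree $0$. The units are such cycles. Hence $\dim\HH_0=r$ means:
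\begin{itemize}
\item[$(*)$] no nonzero combination of chains $e[x_1|\cdots|x_d]$, with $d\geq1$ and all $|x_i|=1$, is a cycle.
\end{itemize}

\begin{lemma}\label{lem:basic}
Let $C$ be rigid and minimal.
\begin{itemize}
\item[(a)] Every subcollection of $C$ is rigid.
\item[(b)] If a new curve $\delta$ meets all curves of $C$ with one and the same sign, then $C\cup\{\delta\}$ is rigid.
\item[(c)] Every curve of $C$ is coherent.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from $(*)$.

For (b), take any model of $C\cup\{\delta\}$. Its restriction to $C$ is isomorphic to the rigid model. Extend this strictly unital isomorphism by the identity and transport the $A_\infty$-structure. The new model restricts to the rigid one. No cycle of morphisms of weight $1$ passes through $\delta$, so $(*)$ holds.

For (c), intersections of both signs give morphisms $x\colon S_i\to S_j$ and $y\colon S_j\to S_i$ of degree $1$. Their two products vanish in $\cA_0$, which has no endomorphisms of degree $2$. Thus $e_i[x|y]$ and $e_j[y|x]$ both have differential $x[y]+y[x]$. Their sum contradicts $(*)$.
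\end{proof}

\begin{prop}\label{prop:mutation}
If $K$ is rigid, then so is $\mu_\g^\pm K$ for every curve $\g$ of $K$.
\end{prop}

\begin{proof}
We may assume that $K$ has no arcs. Let $\g=\g_k$. Call $j\neq k$ \emph{outgoing} if $\Hom^1(S_k,S_j)\neq0$ in $\cA_0$, and \emph{incoming} if $\Hom^1(S_j,S_k)\neq0$. No index is both, by Lemma \ref{lem:basic}(c). Let $T$ be the twist along $S_k$ in $\Tw\cA_u$. The \emph{right mutation} is
\[
S_k'=S_k[-1],\qquad S_j'=TS_j\ \text{ for outgoing }j,\qquad S_j'=S_j\ \text{ otherwise}.
\]
The \emph{left mutation} uses $S_k[1]$, and $T^{-1}S_j$ for incoming $j$. At $u=1$ they give the two mutations $\mu_\g^\pm$. We treat the right mutation, as the other is dual.

First set $u=0$. We claim that each $S'_i$ has endomorphisms of dimension one in degrees $0$ and $3$, and no others. We also claim that for $i\neq j$ the space $\Hom^*(S_i',S_j')$ lies in degrees $1$ and $2$, with
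\begin{equation}\label{eq:dual}
\dim\Hom^2(S_i',S_j')=\dim\Hom^1(S_j',S_i').
\end{equation}
The pairing makes $S_k$ a $3$-spherical object, so $T$ is fully faithful and $TS_k=S_k[-2]$. This proves the claims, except for an outgoing $j$ paired with an incoming $l$. Put $V=\Hom^1(S_k,S_j)$. The triangle $S_j\to S_j'\to V\otimes S_k$ shows that morphisms between $S_j'$ and $S_l$ lie in degrees $1$ and $2$. The only connecting maps in the two long exact sequences are
\[
\Hom^1(S_j,S_l)\to V^\vee\otimes\Hom^2(S_k,S_l),\qquad V\otimes\Hom^1(S_l,S_k)\to\Hom^2(S_l,S_j).
\]
These are transposes under the pairing, which gives \eqref{eq:dual}.

The $S_i'$ generate $\Tw\cA_0$. By Morita invariance of Hochschild homology, their minimal model satisfies $(*)$. The proof of Lemma \ref{lem:basic}(c) and \eqref{eq:dual} now show that each $\Hom^*(S_i',S_j')$ with $i\neq j$ lies in a single degree.

Over $\F_2[u]$, each morphism complex is the sum of a contractible complex and a free complex whose generators are the cohomology at $u=0$. For $i\neq j$ the differential of the latter vanishes by parity. For $i=j$ it vanishes because the cohomology at $u=1$ has rank two. Homological perturbation therefore gives a minimal, strictly unital category over $\F_2[u]$, whose generators have degree equal to their weight. It is $\cA'_u$ for a model $\cA'$ of the mutated collection, and $\cA_0'$ satisfies $(*)$.
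\end{proof}

\subsection{Periodicity}

\begin{prop}\label{prop:period}
Let $K$ be rigid and $J$ a set of labels of curves. Let $\fs$ be a seed, with any frozen variables, whose mutable exchange matrix is $\pm(\langle\g_i,\g_j\rangle)_{i,j\in J}$. If two sequences $\bk,\bk'$ in $J$ satisfy $\mu_\bk\fs=\mu_{\bk'}\fs$, then $\mu_\bk K$ and $\mu_{\bk'}K$ are isomorphic.
\end{prop}

\begin{proof}
By Proposition \ref{prop:mutation} we may assume that $\bk'$ is empty. We will choose the signs of the mutations, depending only on the classes of the curves in $J$, so that the isotopy classes of the members return to the initial ones. Arcs can then be closed one at a time. So we assume that $K$ has no arcs.

The $S_i$ are the simple objects of the heart $\cH$ of a bounded $t$-structure on $\Tw\cA_0$. Left and right mutation give the simple objects of the two tilts at $S_k$ \cite[Sections 3 and 7]{KY}. Every simple object of a heart between $\cH$ and $\cH[1]$ lies in $\cH$ or in $\cH[1]$. At each step use the left mutation in the first case and the right mutation in the second. Then all the hearts stay between $\cH$ and $\cH[1]$.

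With this choice, the classes in $K_0$ of the objects labeled by $J$ obey the recursion for $c$-vectors. A sequence that fixes a seed, for some choice of coefficients, has a permutation matrix as its $C$-matrix \cite{CKLP,Nak}. So the final objects labeled by $J$ lie in $\cH$. The one labeled by $j\notin J$ does too, as its class has coefficient $1$ at $[S_j]$. The final heart is therefore contained in $\cH$, and hence equal to $\cH$. Thus each final object $X\in\Tw\cA_u$ is isomorphic at $u=0$ to some $S_j$, with the same label if $j\notin J$.

The complex $\hom(S_j,X)$ is equivalent to a free complex with generators in degrees $0$ and $3$. The first generator is closed for degree reasons, and it is an isomorphism at $u=0$. By the graded Nakayama lemma its cone has acyclic endomorphisms, so it is an isomorphism over $\F_2[u]$. At $u=1$ this says that the final curve is isomorphic, hence isotopic, to $\g_j$.
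\end{proof}

\section{Rigidity of the configurations of braid words}\label{sec:words}

\subsection{The configuration $K_\alpha$}

Let $\alpha$ be a positive word. The surface $\Sigma_\alpha$ consists of $n$ disks, called \emph{sheets}, and one band from sheet $i$ to sheet $i+1$ for each letter $\s_i$. Each sheet has a base point on its boundary. Starting there, the feet of the bands occur in the order of the letters. We identify letters with bands and write paths as words in the bands. The oriented boundary of $\Sigma_\alpha$ follows the closed braid, with one strand ascending and one descending along each band.

The configuration $K_\alpha$ has the following members, in minimal position.
\begin{itemize}
\item[-] A curve $x'x^{-1}$, called a \emph{face}, for any two consecutive occurrences $x<x'$ of the same generator. The faces form a basis $C_\alpha$ of $H_1(\Sigma_\alpha;\Z)$.
\item[-] An arc $a_x$ for each letter $x$. It runs along $x$ and has both ends just after the feet. Up to sliding its ends, it is a cocore of $x$, and also the path $x^{-1}$ with both ends just before the feet.
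\item[-] An arc $h_{ij}=x_ix_{i+1}\cdots x_{j-1}$ for $i<j$, given by the leftmost subword $\s_i\s_{i+1}\cdots\s_{j-1}$, if there is one.
\end{itemize}
On sheet $k$, the ends of the last arcs lie between the base point and the first foot, in the order
\begin{equation}\label{eq:order}
h_{1k},\ \ldots,\ h_{k-1,k},\ h_{k,k+1},\ \ldots,\ h_{kn}.
\end{equation}
The arcs $h_{ij}$ with the same $i$ are disjoint. Indeed, a longer one starts to the right of a shorter one, runs parallel to it, and leaves it to the right.

Let $x<x'$ be any two occurrences of the same generator. Let $\delta$ be a curve, or a path between base points, that traverses the band $y$ algebraically $\delta_y$ times. Counting crossings in the two sheets gives, for one choice of sign of the pairing,
\begin{equation}\label{eq:int}
\langle\delta,x'x^{-1}\rangle=\delta_x+\delta_{x'}+\sum_{x<y<x'}A(x,y)\,\delta_y .
\end{equation}
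Here $A(x,y)\in\{2,-1,0\}$ is the Cartan matrix entry of the two generators. We apply this to any arc by sliding its ends back to the base points.

Set $\Delta_1=(\s_{n-1})(\s_{n-2}\s_{n-1})\cdots(\s_1\cdots\s_{n-1})$, a reduced word for $w_0$.

\begin{lemma}\label{lem:disjoint}
If $\alpha$ begins with $\Delta_1$, then all the arcs $h_{ij}$ are disjoint, and they only use bands of $\Delta_1$.
\end{lemma}

\begin{proof}
The arc $h_{ij}$ uses an initial part of block $i$, by which we mean $(\s_i\cdots\s_{n-1})$. On sheet $k$ the ends \eqref{eq:order} are followed by the outgoing foot of block $k$. Then come the incoming and outgoing feet of blocks $k-1,\ldots,1$, in this order. The last segments of $h_{k-1,k},\ldots,h_{1k}$ are therefore nested. The first segments of the $h_{kj}$ lie inside the innermost one. Every other segment joins two adjacent feet.
\end{proof}

\subsection{Three moves}

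To \emph{swap} two adjacent ends of arcs is to slide them past each other along $\dd\Sigma$. Commuting two distant letters does not change $K_\alpha$.

\begin{lemma}\label{lem:moves}
\begin{itemize}
\item[(a)] Let $\alpha'$ be obtained by repeating a letter $x$ of $\alpha$. The double of $K_\alpha$ along $a_x$ is a mutation of $K_{\alpha'}$.
\item[(b)] Let $\alpha'$ be obtained by replacing $xyz=\s_i\s_{i+1}\s_i$ with $x'y'z'=\s_{i+1}\s_i\s_{i+1}$. Delete $a_y$ from $K_\alpha$, and swap the ends of $a_x$ and $a_z$ on their common strand. A mutation of the result is isomorphic to $K_{\alpha'}\setminus\{a_{y'}\}$, with $a_x\mapsto a_{z'}$ and $a_z\mapsto a_{x'}$.
\item[(c)] If $\alpha'$ is a cyclic rotation of $\alpha$, then $C_{\alpha'}$ is obtained from $C_\alpha$ by mutations.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Call the two copies $x<x'$, and apply $\mu^-_\g$ to $K_{\alpha'}$ with $\g=x'x^{-1}$. By \eqref{eq:int}, the negative members are $a_x$ and the face containing $x'^{-1}$, if there is one. The twist $\tau_\g^{-1}$ sends $x'\mapsto x$ and $x\mapsto xx'^{-1}x$. That face thus becomes a face of $\alpha$, and $-\g=xx'^{-1}$ is the closure of the arc $a_x$ of $K_\alpha$. The arc $a_x\simeq x^{-1}$ becomes $x^{-1}x'x^{-1}$. Sliding its ends forward through $x$ gives $a'$. Finally $a_{x'}=a''$.

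(b) The boundary strands through the three bands are $xy$, $x^{-1}z$, $y^{-1}z^{-1}$ in $\Sigma_\alpha$. They are $y'z'$, $x'z'^{-1}$, $x'^{-1}y'^{-1}$ in $\Sigma_{\alpha'}$. A band slide gives a diffeomorphism $\Phi$ that matches them. With $\g=zx^{-1}$,
\[
\Phi\colon(x,y,z)\mapsto(y'z'x'^{-1},\,x',\,y'),\qquad \Phi\tau_\g\colon(x,y,z)\mapsto(y',\,z',\,y'x'z'^{-1}).
\]
The table lists every way in which a member other than $\g$ passes through the three bands.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|ccccc|cc}
\delta & x & y & xy & y^{-1} & z^{-1} & a_x\simeq x^{-1} & a_z\simeq y^{-1}z^{-1}x\\ \hline
\langle\delta,\g\rangle & 1 & -1 & 0 & 1 & -1 & -1 & 1\\
\Phi\mu^+_\g(\delta) & y' & x' & y'z' & z'^{-1} & y'^{-1} & x'z'^{-1}y'^{-1}\simeq a_{z'} & x'^{-1}\simeq a_{x'}
\end{array}
\]
The first five columns send faces to faces and $h_{ij}$ to $h_{ij}$. Also $\Phi(-\g)$ is the face $z'x'^{-1}$.

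(c) The two surfaces coincide. Let $x_0$ be the first letter of $\alpha$, and let $x_0<\cdots<x_r$ be the occurrences of its generator. Put $\g_s=x_sx_{s-1}^{-1}$ and $\delta_s=x_sx_0^{-1}$. We apply $\mu^-$ at $\delta_1=\g_1,\delta_2,\ldots,\delta_r$. Inductively, before step $s\geq2$ the curves on these bands are
\[
\g_2,\ \ldots,\ \g_{s-1},\ -\delta_{s-1},\ \delta_s,\ \g_{s+1},\ \ldots,\ \g_r .
\]
By \eqref{eq:int}, the curves $-\delta_{s-1}$ and $\g_{s+1}$ pair to $-1$ with $\delta_s$. All other curves pair to $0$ or $1$, because $x_0$ is the first letter. The two twisted curves become $\g_s$ and $\delta_{s+1}$. This can be checked in homology, since each twist takes place in a torus with one boundary component. We end with $\g_2,\ldots,\g_r,-\delta_r$, which are the faces of the rotated word.
\end{proof}

\subsection{Rigidity of $K_\alpha$}

For the faces alone, the next result is the analogue of the rigidity proved in \cite[Section 3]{CG}.

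\begin{prop}\label{prop:rigid}
The configuration $K_\alpha$ is rigid for every positive word $\alpha$.
\end{prop}

\begin{proof}
We use Lemma \ref{lem:moves} and Proposition \ref{prop:mutation} throughout. First we show that $C_\alpha$ is rigid, by induction on the length. If no generator is repeated, then $C_\alpha$ is empty. Otherwise braid moves and rotations bring $\alpha$ to the form $\s_i\s_i\alpha'$. This follows from \cite[Theorem 3.2.9]{GP}, since a permutation of minimal length in its conjugacy class is a product of distinct generators. The first face now meets the others in at most one point, and those form $C_{\s_i\alpha'}$. Lemma \ref{lem:basic}(b) applies.

The collection $C_\alpha\cup\{\widehat a_x\}$ is rigid by Lemma \ref{lem:moves}(a).

For $C_\alpha\cup\{\widehat h_{ij}\}$, Lemma \ref{lem:basic}(a) allows us to append letters to the right of $\alpha$. So we may assume that $\alpha$ represents a power of $\Delta$. After braid moves, it begins with $\s_i\cdots\s_{j-1}$. Then $h_{ij}$ runs along $\dd\Sigma_\alpha$ until it crosses the last of these bands, which carries at most one face. Lemma \ref{lem:basic}(b) applies again.
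\end{proof}

\section{Presentations of Legendrian graphs}\label{sec:pres}

\subsection{Presentations and their fillings}

Let $K$ be a configuration on a connected surface $\Sigma$, and co-orient its members using the orientation of $\Sigma$. Round the corners of $D^*\Sigma$ and attach Weinstein handles along the conormal lifts of the curves. Call the result $W(K)$. Its boundary contains a trivalent Legendrian graph $G(K)$, the union of $\dd\Sigma$ and the lifts of the arcs. An end of an arc is initial or terminal according to the side of $\dd\Sigma$, in the contact plane, on which its lift leaves.

\begin{definition}
Let $G\subset S^3$ be an oriented Legendrian link $\La$ with labeled Legendrian arcs attached. A \emph{presentation} $P=(K,\varphi)$ of $G$ is a configuration $K$ and a contactomorphism $\varphi\colon\dd W(K)\to S^3$ that takes $G(K)$ to $G$, respecting orientations and labels. Two presentations are \emph{equivalent} if they are related by diffeomorphisms of surfaces, planar moves, and isotopies of $\varphi$ through such maps.\hfill$\Box$
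\end{definition}

By Gromov's theorems \cite{Gro}, $\varphi$ extends to a symplectomorphism from the completion of $W(K)$ to $\R^4$, uniquely up to Hamiltonian isotopy. The image of $\Sigma$ is an embedded exact filling $L(P)$ of $\La$. The cores of the handles form an $\bL$-compressing system for it, and the conormal of each arc is a Lagrangian half-disk.

Equivalent presentations have Hamiltonian isotopic fillings, disks and half-disks, up to the planar moves. Indeed, a contact isotopy that preserves $G$ has a Hamiltonian vanishing on $G$. Its cutoff in the cylindrical end therefore preserves the cone over $G$.

A \emph{standard handlebody} is a Darboux ball with contact $1$-handles attached. Its group of contactomorphisms that are the identity near the boundary is weakly contractible \cite{FMP}. We call $G$ \emph{full} if every component of $\La$ meets an arc and the complement of a standard neighborhood of $G$ is a standard handlebody.

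\begin{prop}\label{prop:unique}
Two presentations of a full graph with isomorphic minimal configurations are equivalent.
\end{prop}

\begin{proof}
By Lemma \ref{lem:planar}(b) we may assume that the configurations are equal. Then $\varphi'\varphi^{-1}$ preserves each vertex and each oriented edge of $G$. By the neighborhood theorem for Legendrian graphs, it is isotopic through such maps to one that is the identity near $G$. That map is supported in a standard handlebody, so it is isotopic to the identity.
\end{proof}

Let $\g$ be a coherent curve of a minimal $K$, and $K'$ the $\g$-exchange. By \cite[Theorem 1.5]{STW}, there is an isomorphism of the completions of $W(K)$ and $W(K')$ under which the new surface is the disk surgery of the old one along the disk of $\g$. The construction is local near that disk. At infinity it takes the lift of any strand crossing $\g$ to the lift of its exchange, so it takes $G(K)$ to $G(K')$. By Lemma \ref{lem:planar} we can make $K'$ minimal, and we obtain a presentation $\mu_\g P$ of the same graph. If $K$ is rigid, this can be iterated indefinitely, by Lemma \ref{lem:basic}(c) and Proposition \ref{prop:mutation}.

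\subsection{The graph of a braid word}

Use coordinates $(\theta,y,z)$ on $J^1S^1$. At a crossing of the front of $\La(\eta)$, the segment in the $y$-direction between the two strands is Legendrian. We call it the \emph{crossing arc}. We fix the co-orientation convention so that it runs from the descending strand to the ascending one. Given a set of \emph{marked} letters of $\eta$, we attach their crossing arcs to $\La(\eta)$.

We also identify $J^1S^1$ with $T^\infty\R^2$, so that the fiber over a point $p$ has front $z=\langle p,e^{i\theta}\rangle$. The fibers over $n$ generic points form the unlink $\La(\Delta^2)$. Its crossing arcs are the conormal lifts of the segments between the points.

In a word for $\Delta$, number the strands by their final heights, and let $[i,j]$ be the crossing of strands $i<j$. Let $\Delta_0$ be the word whose crossings occur in lexicographic order. Along strand $k$ they then occur in the order \eqref{eq:order}. This word is realized by points in convex position.

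\begin{definition}
The graph $G_\alpha$ is $\La(\Delta_0\alpha\Delta)$ with all letters of $\Delta_0\alpha$ marked.\hfill$\Box$
\end{definition}

A \emph{triangle} is a factor $\s_i\s_{i\pm1}\s_i$, up to commutations. Its \emph{middle strand} is the one through both outer crossings. The outer crossing arcs leave this strand on opposite sides. If the middle letter is unmarked, they persist through the braid move, and their ends on the middle strand are swapped. This does not change a standard neighborhood of the graph.

\begin{lemma}\label{lem:full}
The graph $G_\alpha$ is full. It stays full if the middle letter of one triangle is unmarked.
\end{lemma}

\begin{proof}
Call a disk in the complement a \emph{product disk} if its boundary meets the dividing set twice. Cutting along it removes a contact $1$-handle, which does not affect whether the complement is standard.

Consider the region of the front between two consecutive letters $\s_i$, and suppose all its corners are marked. It lifts to a disk bounded by a cycle of the graph. Along its boundary this disk is tangent to $\xi_{st}$ only at the left and right corners, so it is a product disk. Cutting along it amounts to deleting any one edge of the cycle, other than the arcs at those two corners.

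For a triangle we delete the middle arc. This reduces the second claim to the first, and it shows that braid moves on marked letters preserve fullness. For a factor $\s_i\s_i$ we delete one side of the bigon. What remains contracts to a $4$-valent vertex, as does a single marked letter. So we may reduce $\Delta_0\alpha$ to $\Delta_0$.

The graph now consists of the fibers over points in convex position and the lifts of all chords. Each $[i,j]$ with $j>i+1$ is a corner of the region between $[i,j-1]$ and $[i+1,j]$. Delete these arcs in order of decreasing $j-i$. A chain of $n$ unlinked standard unknots remains. They bound disjoint product disks, which in $T^\infty\R^2$ lie over rays pointing away from the convex hull. These disks cut the complement into a ball.
\end{proof}

\subsection{Weave moves on presentations}

Swapping an initial end with a terminal end creates one intersection point. It is the first point on one arc and the last on the other, so tautness is preserved. Thus a braid move with unmarked middle letter acts on presentations by a swap, followed by Lemma \ref{lem:planar}(a). The filling is concatenated with the trace of the Legendrian isotopy. The next lemma supplies the middle arc.

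\begin{lemma}\label{lem:triangle}
Consider a minimal presentation and a triangle in which only the outer letters are marked. Let $a$ be the arc that ends on the middle strand and $b$ the one that starts there. Suppose that $a\cap b=\emptyset$, and that no lift of a member first meets a lift of $a$ and later meets the adjacent lift of $b$. Let $ab$ be the arc obtained by joining $a$ to $b$ along $\dd\Sigma$ and pushing off. Then adding $ab$ and swapping the two ends gives a taut presentation of the graph after the braid move, with all three letters marked.
\end{lemma}

\begin{proof}
The arc $ab$ is disjoint from $a$ and $b$. It meets the other members next to their intersections with $a$ and $b$. So the hypothesis gives tautness.

Let $\pi$ be the path in the graph formed by the two outer arcs and the segment between them. It has two small push-offs with ends on $\La$, one positive and one negative for the contact form. They are distinguished by the positions of their ends. The lift of $ab$ is one of them, because $ab$ shrinks monotonically through parallel curves onto $a$, $b$ and the boundary segment. The new middle crossing arc is also one of them. To see this, view the strands as the fibers over the vertices of a plane triangle, and sweep one side monotonically onto the other two.

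Suppose that $b$ precedes $a$ on the middle strand before the move. The arcs $a,b,ab$ cut a hexagon out of $\Sigma$, so $ab$ starts just after $a$ starts and ends just before $b$ ends. After the move, the middle crossing also comes after that of $a$ and before that of $b$. Hence the two push-offs agree. The other order is symmetric.
\end{proof}

\begin{lemma}\label{lem:double}
Let $a$ be the arc of a marked letter $\s_i$ in a presentation $P$. The double along $a$ presents the graph in which this letter is replaced by $\s_i\s_i$, with crossing arcs $a'$ and $a''$. Its filling is $L(P)$ concatenated with the cobordism of a trivalent weave vertex.
\end{lemma}

\begin{proof}
The trivalent vertex is the Lagrangian plane $\{\zeta=\nu^2\}$ in $(\C^2,\operatorname{Re}\,d\nu\wedge d\zeta)$, a filling of $\La(\s_1^3)$ \cite{CZ}. Over its three weave edges lie the half-disks
\[
H_\omega=\{(\zeta,\nu)=(\omega^2s,\omega t):t\in i\R,\ s\in\R,\ s\leq t^2\},\qquad\omega^3=1,
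\]
which end on the three crossing arcs. The shear $(\zeta,\nu)\mapsto(\zeta-\nu^2,\nu)$ takes the plane to the zero section of $T^*\C_\nu$, and takes $H_\omega$ to a conormal half-plane of the line $\omega i\R$. So the model is presented by a disk with three diameters, whose initial and terminal ends alternate.

Concatenation with the trivalent cobordism is the boundary connected sum with this model, along Darboux balls around the lift of $a$ and around the end of $H_1$. It glues the disk to $\Sigma$ along two intervals, as a band. It also glues $H_1$ to the half-disk of $a$, giving a disk bounded by $\widehat a$. The other two diameters are $a'$ and $a''$.
\end{proof}

\begin{remark}\label{rmk:newsheet}
Suppose instead that the letter is unmarked, and that its crossing arc joins the presented graph to an additional standard unknot, which bounds a disk disjoint from both. Shrink the unknot along the arc. Repeating the letter is then a connected sum with the model above, with $H_1$ omitted. It is presented by attaching a new sheet along a band, with the arcs $a',a''$ and no new curve.\hfill$\Box$
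\end{remark}

\subsection{The presentation of $G_\alpha$}

Put $\kappa=\s_1\cdots\s_{n-1}$.

\begin{prop}\label{prop:exist}
If $\alpha$ ends with $\kappa$, then $G_\alpha$ has a presentation $P_\alpha$ with configuration $K_\alpha$. The arc $a_x$ corresponds to the letter $x$, and $h_{ij}$ to the crossing $[i,j]$. The filling $L(P_\alpha)$ is that of a Demazure weave for $\Delta_0\alpha$.
\end{prop}

\begin{proof}
We construct $P_{\s_i\alpha}$ from $P_\alpha$ in three steps.

\emph{Step 1.} Forget the arcs $h_{ij}$ with $j>i+1$. Apply the braid moves on the strands $i,i+1,j$, for $j=i+2,\ldots,n$. By \eqref{eq:order}, each acts on a triangle with unmarked middle crossing $[i,j]$. Afterwards $[i,i+1]$ is the last crossing of the half twist.

\emph{Step 2.} Double along $h_{i,i+1}$, using Lemma \ref{lem:double}. The surface becomes $\Sigma_{\s_i\alpha}$, with a new first band $x$. The new curve $\g$ is the face containing $x^{-1}$. We have $a''=a_x$, and $a'$ is the new $h_{i,i+1}$.

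\emph{Step 3.} Undo the braid moves, for $j=n,\ldots,i+2$, using Lemma \ref{lem:triangle} with $a=a'$ and $b=h_{i+1,j}$. The added arc $xh_{i+1,j}$ is the new $h_{ij}$, and the ends return to the order \eqref{eq:order}.

We check the hypotheses of Lemma \ref{lem:triangle} in Step 3. The arc $a'$ is a cocore of $x$ with one end slid backwards. It meets only $a''$, $\g$, and the arcs $h_{i+1,j'}$ with $j'>j$, with which it has been swapped. Of these, only $\g$ can meet $b$. The region between the adjacent lifts of $a'$ and $b$ is on the side of the cocore that faces sheet $i+1$. Since $\g$ descends along $x$, it leaves this region through $a'$. So it can meet that lift of $b$ only before it meets $a'$.

It remains to construct $P_\kappa$. Start with the single strand $n$, presented by a disk, and add the strand $i$ and the letter $\s_i$ for $i=n-1,\ldots,1$. Introduce strand $i$ as the fiber over a point $p$ close to the point $q$ of strand $i+1$, placed so that $[i,i+1]$ is the last crossing of the half twist. This is the position after Step 1. The ray that starts at $p$ and points away from $q$ misses the convex hull of the other points. Its fibers also pass below the letters already inserted. So the new strand bounds a disk disjoint from the graph, and Remark \ref{rmk:newsheet} replaces Step 2. Step 3 is unchanged.

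The whole construction starts from disks filling the unlink and uses only braid moves and trivalent vertices. This gives the last claim.
\end{proof}

\section{One Lagrangian filling for each cluster seed}\label{sec:proof}

\subsection{Toric charts}

Let $\mathfrak t\subset\La=\La(\beta\Delta)$ be the marked points. The fillings below come from weaves and disk surgeries, so they are oriented and have zero Maslov class. We use the following known results.

\begin{itemize}
\item[(F1)] A filling $L$ gives an open torus $T_L\subset X(\beta)$, invariant under Hamiltonian isotopy. Its characters are the merodromies $X_\rho$, for $\rho\in H_1(L\setminus\mathfrak t,\La\setminus\mathfrak t)$. This lattice is dual to $H_1(L,\mathfrak t)$. See \cite{JT,CW}.

\item[(F2)] For a Demazure weave $\fw$ we have $T_{L_\fw}=T_{\fs_\fw}$. The cluster variables are dual to the Lusztig cycles, and the exchange matrix is their intersection matrix. A vertex is mutable exactly when its cycle has weight zero on all bottom edges. Any two Demazure weaves for $\beta$ are related by local equivalences and local mutations, which respectively preserve and mutate the seed. The ring $\C[X(\beta)]$ is factorial, and the cluster variables and exchange binomials are irreducible. See \cite{CGGLSS}, and \cite[Theorems A and B]{Cas26} for a summary.

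\item[(F3)] Let $L'$ be the disk surgery of $L$ along $\g$. On $T_{L'}$, the function $X_\rho$ is a monomial times $(1\pm X_\g)^{\langle\rho,\g\rangle}$, for a universal choice of sign of the pairing. If $\langle\rho,\g\rangle=0$, it is the merodromy of $L'$ along $\rho$, up to sign. See \cite[Theorem 1.9]{STW} and \cite[Section 4]{CW}. This formula does not depend on $\La$, because $L$ and $L'$ are the two fillings of a Hopf link in a ball around the disk, followed by the same cobordism.
\end{itemize}

We say that $(L,\Gamma)$ \emph{realizes} $\fs$ if $T_L=T_\fs$ and $\Gamma$ has as many curves as $\fs$ has mutable vertices.

\begin{lemma}\label{lem:realize}
If $(L,\Gamma)$ realizes $\fs$, then the curves of $\Gamma$ are dual to the mutable cluster variables. Surgery along the curve dual to $A_k$ gives a filling with torus $T_{\mu_k\fs}$.
\end{lemma}

\begin{proof}
Up to scalars, the variables $A_j$ of $\fs$ are characters $X_{\rho_j}$ that form a basis. Let $L'$ be the surgery along $\g\in\Gamma$. By (F3), $A_j$ has order $\langle\rho_j,\g\rangle$ along the divisor $\{1\pm X_\g=0\}$ of $T_{L'}$. These orders are nonnegative, and they vanish for frozen $j$. At most one is nonzero, because the $A_j$ are coprime. As $\g$ is primitive, it is dual to one mutable variable $A_k$. Distinct curves give distinct variables, by linear independence.

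The torus $T_{L'}$ thus has coordinates $A_j$, $j\neq k$, and $B=(1\pm X_\g)/A_k$. The mutated variable $A_k'$ is regular on it, so $1\pm X_\g$ divides the exchange binomial $A_kA_k'$. By irreducibility, $B$ is $A'_k$ times a monomial in the other variables. Hence $T_{L'}=T_{\mu_k\fs}$.
\end{proof}

Mutation changes the other curves only by multiples of $\g_k$. So the mutated $j$th curve is still the one dual to $A_j$, and labels are preserved.

\subsection{Resolving crossings}

Let $P$ be a presentation of $\La(\eta)$ with some letters marked. Let $E$ be a set of marked letters whose arcs in $\Sigma$ are pairwise disjoint. For each of these arcs $a$, take close parallel copies $a^-$ and $a^+$ on its two sides. Remove the strip between them from $L(P)$, and add the conormal half-disks of $a^-$ and $a^+$. Round the corners so that no net area is enclosed. This gives an embedded exact Lagrangian $\Res(P)$.

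At infinity, the two strands at each such crossing are reconnected along the positive and negative push-offs of the crossing arc. In the front, they are replaced by their maximum and their minimum. So $\Res(P)$ is a filling of $\La(\eta')$, where $\eta'$ is $\eta$ with the letters of $E$ deleted.

The construction takes place in an arbitrarily small neighborhood of the half-disks of $E$. This has three consequences.
\begin{itemize}
\item[(R1)] Equivalences that keep the arcs of $E$ disjoint change $\Res(P)$ by a Hamiltonian isotopy. This includes those of Proposition \ref{prop:unique}.
\item[(R2)] The curves that avoid the arcs of $E$ keep their disks in $\Res(P)$. Surgery along such a curve commutes with $\Res$.
\item[(R3)] Braid moves and trivalent cobordisms on letters outside $E$ commute with $\Res$.
\end{itemize}

We also need that the unlink $\La(\Delta^2)$ has only one filling by $n$ disks. C\^ot\'e and Dimitroglou Rizell \cite{CDR} prove the following for an open Riemann surface $S$ of finite type: a Lagrangian plane in $T^*S$ that agrees with a fiber outside a compact set is Hamiltonian isotopic to that fiber. Apply this to the disks one at a time, where $S$ is $\R^2$ minus the points whose disks are already fibers.

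\subsection{Proof of Theorem \ref{thm:main}}

For a word $\alpha$ ending with $\kappa$, let $\cP_\alpha$ be the set of presentations $\mu_\bk P_\alpha$ of $G_\alpha$. They exist for all sequences $\bk$, and they are rigid, by Propositions \ref{prop:exist}, \ref{prop:rigid} and \ref{prop:mutation}. Let $E$ consist of the letters of $\Delta_0$ and of the final $\kappa$. Deleting $E$ from $\Delta_0\beta\kappa\Delta$ leaves $\beta\Delta$.

\medskip
\emph{Step 1: a presentation for each weave.} Let $\fw$ be a Demazure weave from $\beta$ to $\Delta_1$. Read it upwards and append $\kappa$, to obtain words $\alpha_0=\Delta_1\kappa,\ \alpha_1,\ \ldots,\ \alpha_m=\beta\kappa$. We construct $Q_l\in\cP_{\alpha_l}$, with $Q_0=P_{\alpha_0}$, such that $Q_{l+1}$ is obtained from $Q_l$ by the corresponding weave move. Commutations need no argument. Write $Q_l=\mu_\bk P_{\alpha_l}$.

If a letter is repeated, double $Q_l$ along its arc, by Lemma \ref{lem:double}. Doubling commutes with mutations at the old curves. By Lemma \ref{lem:moves}(a), the resulting configuration is isomorphic to that of a member $Q_{l+1}$ of $\cP_{\alpha_{l+1}}$. The two presentations are equivalent, by Lemma \ref{lem:full} and Proposition \ref{prop:unique}.

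For a braid move, forget the middle arc of $Q_l$ and swap the ends. Swaps also commute with mutations. By Lemma \ref{lem:moves}(b), the resulting configuration is that of a member $Q_{l+1}$ of $\cP_{\alpha_{l+1}}$ with its middle arc forgotten. The graph without this arc is still full, so the two presentations are again equivalent.

Put $Q_\fw=Q_m$. The arcs of $E$ are pairwise disjoint in $Q_0$ by Lemma \ref{lem:disjoint}, and the moves keep them so. The filling $\Res(Q_0)$ of the unlink $\La(\Delta_1\Delta)$ has Euler characteristic
\[
\bigl(n-\ell(\Delta_1)-\ell(\kappa)\bigr)+\ell(\Delta_0)+\ell(\kappa)=n.
\]
It has no closed components, so it consists of $n$ disks and is the standard filling. By (R1) and (R3),
\begin{equation}\label{eq:res}
\Res(Q_\fw)\ \text{ is Hamiltonian isotopic to }\ L_\fw .
\end{equation}
Likewise $L(Q_\fw)=L_{\fw^+}$, where $\fw^+$ is the Demazure weave for $\Delta_0\beta\kappa$ that first applies $\fw$ to $\beta$ and then follows the weave of $P_{\alpha_0}$.

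\medskip
\emph{Step 2: the compressing system.} The cluster algebra $\C[X(\Delta_0\beta\kappa)]$ is that of the rainbow closure of $\beta\kappa$. It has one mutable vertex for each face. So $P_{\beta\kappa}$ realizes one of its seeds, by Proposition \ref{prop:exist} and (F2). By Lemma \ref{lem:realize}, each $\mu_\bk P_{\beta\kappa}$ realizes the corresponding mutated seed. In particular $Q_\fw$ realizes $\fs_{\fw^+}$, and its curves represent the mutable Lusztig cycles of $\fw^+$, up to a common sign.

Let $J$ be the set of mutable vertices of $\fw$. Their Lusztig cycles vanish on the bottom edges of $\fw$. They are therefore also mutable in $\fw^+$, and are supported over $\fw$, away from the arcs of $E$. Hence the curves labeled by $J$ have algebraic intersection zero with these arcs. By rigidity and Lemma \ref{lem:basic}(c), they are disjoint from them. By (R2) and \eqref{eq:res}, they form an $\bL$-compressing system on $L_\fw$, and this pair realizes $\fs_\fw$.

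\medskip
\emph{Step 3: the family.} Fix $\fw$. For a seed $\fs=\mu_\bk\fs_\fw$, with $\bk$ a sequence in $J$, define
\[
L_\fs=\Res(\mu_\bk Q_\fw),
\]
and let $\Gamma_\fs$ consist of the curves and disks labeled by $J$. Mutations in $J$ leave the arcs of $E$ unchanged and disjoint from these curves, so this is defined. By (R2), the pair is obtained from that of Step 2 by the disk surgeries $\bk$ and planar moves. It realizes $\fs$ by Lemma \ref{lem:realize}. This proves (i).

Suppose that $\mu_\bk\fs_\fw=\mu_{\bk'}\fs_\fw$. The configurations of $\mu_\bk Q_\fw$ and $\mu_{\bk'}Q_\fw$ are isomorphic by Proposition \ref{prop:period}, with only the labels in $J$ permuted. The graph $G_{\beta\kappa}$ is full, so the presentations are equivalent by Proposition \ref{prop:unique}. By (R1), the pair $(L_\fs,\Gamma_\fs)$ is independent of $\bk$, up to Hamiltonian isotopy and triple point moves. Applying this to the sequence $\bk$ followed by $k$ proves (ii).

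Finally, let $\fw'$ be another Demazure weave. By (F2), it is obtained from $\fw$ by equivalences and a sequence $\bk$ of weave mutations. The same moves take $\fw^+$ to $\fw'^+$. So $\mu_\bk Q_\fw$ and $Q_{\fw'}$ are members of $\cP_{\beta\kappa}$ that realize the same seed. They are equivalent by Propositions \ref{prop:period} and \ref{prop:unique}. By (R1) and \eqref{eq:res}, $L_{\fs_{\fw'}}$ is Hamiltonian isotopic to $L_{\fw'}$. This proves (iii).\hfill$\Box$

\end{document}
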